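\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Sp}{\mathbb S}
\newcommand{\Tz}{\mathring T}
\newcommand{\Sz}{\mathring S}
\newcommand{\nz}{\mathring\nabla}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bp}{\mathbf p}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Proof}{\noindent\textbf{Proof}: }
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
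\newtheorem{definition}{Definition}

\title[Kerr--AdS ends for AH initial data]{Kerr--anti-de Sitter ends for asymptotically hyperbolic relativistic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Corvino--Schoen gluing theorem for vacuum initial data with a negative cosmological constant in space dimension $n\ge4$, and we show that it fails for $n=3$. In that dimension a Kerr--anti-de Sitter end can still be attached at a finite price in energy, which we determine for time-symmetric data. The main tool is a Poincar\'e--Korn type estimate on distant hyperbolic annuli, with the optimal growth of the constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Corvino and Schoen \cite{Co,CS} (see also \cite{CD03}), suitably decaying asymptotically flat vacuum data with timelike energy-momentum can be made exactly Kerr outside a large compact set, with an arbitrarily small change of the global charges. Cortier \cite{Cor} obtained an analogue for a positive cosmological constant. For a negative one, Chru\'sciel and Delay \cite{CD09} attached Schwarzschild--anti-de Sitter ends to time-symmetric data under an extra hypothesis: smallness if $n\ge3$, fast decay if $n\ge5$, or a genericity condition if $n\ge9$. To our knowledge the question for general data has stayed open in every dimension. We answer it as follows.
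\begin{itemize}
\item If $n\ge4$, all vacuum data with timelike charges can be glued to a Kerr--anti-de Sitter (Kerr--AdS) end, arbitrarily far out and with an arbitrarily small change of the charges (Theorem \ref{main}). The deformation tends to zero at every rate below $n-2$ that the data allow, and this threshold is sharp (Theorem \ref{closed}).
\item If $n=3$ this is false (Theorems \ref{closed} and \ref{lsc}). Gluing is nevertheless possible as soon as the mass aspect of the new end is pointwise larger than the given one (Theorem \ref{waves}). For time-symmetric data the corresponding weak inequality is necessary (Theorem \ref{lsc}). We do not determine the optimal price for general non time-symmetric deformations.
\end{itemize}

We start from the idea behind the Hilbert manifold structure of Delay and Fougeirol \cite{DF}. Near infinity, the adjoint of the linearized constraint operator reduces to the Hessian type operator $\Tz V=\nz^2V-Vb$ and the Killing operator $\Sz$. Poincar\'e and Korn estimates for these two, on a region with an inner boundary and with no boundary condition, then lead to surjectivity. In \cite{DF} the region is a whole end, and the weights exclude lapses and shifts of linear growth. We prove the estimate, in dual form, on annuli, where such fields cannot be excluded. They form an infinite dimensional family of approximate Killing initial data (KIDs), and they make the constant grow like the square of the radius. Comparing this loss with the quadratic terms singles out the dimension four.

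Several other ideas are borrowed. Chru\'sciel, Galloway, Nguyen and Paetz \cite{CGNP} redistribute the mass aspect for $n\ge4$ with a trace-free perturbation of order $r^{2-n}$, keeping only an inequality on the scalar curvature. Our correction of the slow modes follows theirs. Bogovski\u\i\ operators were brought to gluing problems in \cite{MOT} and to hyperbolic space in \cite{CCN}. Absorbing an excess of energy with gravitational waves is the principle of obstruction-free gluing \cite{CR,MOT}. The mass aspect is treated as a distribution in \cite{GS}. The spinorial identity of the last section is that of gauged supergravity \cite{KP,Ra}, used here with an auxiliary magnetic field.

\section{Notations and conventions}

Let $n\ge3$ and $d=n-1$. The unit sphere of dimension $d$ is $(\Sp,h)$, with connection $D$ and Laplacian $\Delta$. The hyperbolic metric is
$$b=ds^2+r^2h,\qquad r=\sinh s,$$
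with connection $\nz$, and we set $\kappa=\coth s-1=e^{-s}/r$. Everything takes place in an end $\{s>s_0\}$, so the rest of the manifold is arbitrary. Unless stated otherwise, a tensor tangent to the spheres is identified with an $s$-dependent tensor on $\Sp$ by means of orthonormal frames.

\subsection{The constraint operator.}
With the cosmological constant $-n(n-1)/2$, the vacuum constraints are $\Phi=0$, where
$$\Phi(g,K)=\big(R(g)+n(n-1)-|K|^2+(\tr K)^2,\ 2\dv(K-(\tr K)g)\big).$$
We put $\gamma=g-b$ and use the variables
$$e=(k,\pi),\qquad k=\gamma-(\tr_b\gamma)b,\qquad \pi=2(K-(\tr_bK)b).$$
Then $\Phi(e)=Pe+\cQ(e)$, where $\cQ$ vanishes to second order and
$$Pe=(\dv\dv k-\tr k,\ \dv\pi),\qquad P^*(V,X)=(\Tz V,-\Sz X).$$
Here $\Tz V=\nz^2V-Vb$ and $\Sz X=\nz_{(i}X_{j)}$.

\begin{definition}
Data of order $\tau>n/2$ are smooth solutions of $\Phi(e)=0$ on an end with $|\nz^je|=O(r^{-\tau})$ for all $j$. A field $e$ is smooth at infinity if the frame components of $r^ne$ are smooth functions on $\{1/r\ge0\}\times\Sp$.
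\end{definition}

\subsection{Annuli and norms.}
Fix $L\ge1$ and $\alpha\in(0,1)$. For $t$ large we set
$$\lambda=e^t,\qquad A=[t,t+L]\times\Sp,\qquad\chi_t=\chi(s-t),$$
where $\chi$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a perturbation $v=(k,\pi)$, a source $f=(f_0,f_1)$ and a tensor $m$ on $\Sp$, we put
$$\|v\|_j=\|k\|_{C^{j+2,\alpha}}+\|\pi\|_{C^{j+1,\alpha}},\qquad\|f\|_j=\|f\|_{C^{j,\alpha}},\qquad|m|_j=\sum_{i\le j}\lambda^{-i}\sup|D^im|,$$
with H\"older norms taken on $A$ with respect to $b$. A field supported in $A$ has the stated regularity across $\partial A$.

Constants never depend on $t$. Those written $C$ or $C_j$ do not depend on $L$ either, while those implicit in $O(\cdot)$ and $o(\cdot)$ may. A linear map has \emph{size} $\lambda^a$ if, for some $j_0$ and every $j$, its norm from index $j+j_0$ to index $j$ is $O(\lambda^a)$.

\section{Preliminary analysis}

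We use the Bogovski\u\i\ operator $B$ of a bounded Euclidean domain $U$ which is star-shaped with respect to a ball \cite{CM}. It is a pseudodifferential operator of order $-1$ which preserves support in $\overline U$. It satisfies $\partial_iB_if=f-\omega\int f$, where $\omega$ is a fixed bump function in the ball.

\begin{lemma}\label{local}
There are linear operators $\cB$ and $\cK$, preserving support in $A$, with
$$f=P\cB f+\cK f,\qquad\|\cB f\|_j\le C_j\|f\|_j,\qquad\|\cK f\|_j\le C_j\|f\|_0 .$$
The operator $\cB$ is pseudodifferential, of order $-2$ on $f_0$ and $-1$ on $f_1$. The same bounds hold with weights $r^a$.
\end{lemma}
\Proof Cover $A$ by balls of a small fixed radius, centred in $A$ and with bounded overlap. Their intersections $U$ with $A$ are uniformly star-shaped with respect to smaller balls. By a partition of unity it is enough to treat one of them.

In Klein coordinates $z$ centred in $U$, geodesics are straight lines. With $\Omega=(1-|z|^2)^{-1/2}$, we have $\Tz(\Omega u)=\Omega\,\partial^2u$ and $\Sz(\Omega^2x)=\Omega^2\partial_{(i}x_{j)}$ for a function $u$ and a $1$-form $x$. By duality, $P$ is conjugate through powers of $\Omega$ to $(\partial_i\partial_jk^{ij},\partial_j\pi^{ij})$. Put
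$$k^{ij}=B_{(i}B_{j)}f_0,\qquad m^{ij}=B_jf_1^i,\qquad c^{ijl}=B_lm^{[ij]},\qquad\pi^{ij}=m^{(ij)}+\partial_l(c^{ilj}+c^{jli}).$$
Then $\partial_i\partial_jk^{ij}=f_0$ and $\partial_j\pi^{ij}=f_1^i$, up to finite rank operators with values in $C_c^\infty(U)$. These remainders define $\cK$. Weights are harmless because $r$ varies by a bounded factor on $U$.\fin

On $\Sp$, let $\cD_0N$ and $\cD_1Z$ be the trace-free parts of $D^2N$ and of $D_{(A}Z_{B)}$. Both operators have injective symbols. We denote by $\Pi$ the $L^2$-projection onto
$$\fg=\ker\cD_0\oplus\ker\cD_1,$$
the spherical harmonics of degree at most one and the conformal Killing fields. We will use the identity $\dv\dv\cD_0=\frac{d-1}{d}\Delta(\Delta+d)$. Inverting $\cD_i^*\cD_i$ off its kernel gives the following lemma.

\begin{lemma}\label{sphere}
There are pseudodifferential operators $\cG_0,\cG_1$ on $\Sp$, of orders $-2$ and $-1$, with values in trace-free symmetric tensors, such that
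$$\dv\dv\cG_0=1-\Pi,\qquad\dv\cG_1=1-\Pi .$$
They commute with rotations and are bounded on $L^\infty$, so $|\cG_im|_j\le C_j|m|_j$.
\end{lemma}

\section{The operators $\Tz$ and $\Sz$}

For functions $N,w$ and a vector field $Z$ on $\Sp$, define
$$V_N=N\cosh s+\tfrac1de^{-s}\Delta N,\qquad X_{Z,w}=w\,\partial_s+Z+\kappa\,Dw .$$
In the second formula, $Z$ and $Dw$ are lifted as vector fields on the product, so their $b$-length is of order $r$. We write $X_Z$ for $X_{Z,w}$ when $w=-\frac1d\dv Z$, and $\xi_\eta=(V_N,X_Z)$ for $\eta=(N,Z)$.

\begin{lemma}\label{kids}
Let $\tilde N=N+\frac1d\Delta N$.
\begin{enumerate}
\item[(i)] $\Tz V_N$ has no $ss$ component. Its mixed part is $-r^{-2}D\tilde N$, and its tangential part is $r^{-1}(\cD_0N+\kappa D^2\tilde N)$.
\item[(ii)] The tangential trace of $\Tz(e^{-s}w)$ is $r^{-1}(\kappa\Delta w-d\,w)$.
\item[(iii)] $\Sz X_{Z,w}$ is tangential and equal to $D_{(A}Z_{B)}+wh+\kappa(D^2w+wh)$. For $X_Z$ the first two terms add up to $\cD_1Z$.
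\end{enumerate}
\end{lemma}
\Proof In coordinate components, with $'=\partial_s$ and $X=w\partial_s+Y$,
\begin{gather*}
\Tz_{ss}=V''-V,\quad\Tz_{sA}=D_A(V'-V\coth s),\quad\Tz_{AB}=D_AD_BV+(rr'V'-r^2V)h_{AB},\\
\Sz_{ss}=w',\quad2\Sz_{sA}=r^2Y_A'+D_Aw,\quad\Sz_{AB}=r^2D_{(A}Y_{B)}+rr'wh_{AB}.
\end{gather*}
It remains to substitute, using $V_N=\tilde N\cosh s+(N-\tilde N)\sinh s$ and $\kappa'=-r^{-2}$.\fin

For $\eta\in\fg$ the $\xi_\eta$ are the KIDs of anti-de Sitter space. For other $\eta$ they are approximate KIDs: $\xi_\eta=O(r)$, while $\Tz V_N=O(r^{-1})$ and $\Sz X_Z=O(1)$. We use them to define the flux
$$F_t(e,\eta)=\int\langle[P,\chi_t]e,\xi_\eta\rangle\,d\mu(b).$$
Integration by parts gives
\begin{equation}\label{flux}
F_t(e,\eta)-F_{t_0}(e,\eta)=\int(\chi_{t_0}-\chi_t)\big(\langle Pe,\xi_\eta\rangle-\langle e,P^*\xi_\eta\rangle\big)\,d\mu(b).
\end{equation}

\begin{lemma}\label{charges}
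Let $e$ be data of order $\tau$.
\begin{enumerate}
\item[(i)] On $\fg$ we have $F_t(e,\cdot)=\bp(e)+O(\lambda^{n-2\tau})$ for some $\bp(e)\in\fg^*$, the charges of $e$.
\item[(ii)] If $\tau>n-2$, then $\langle\mu,N\rangle=\lim F_t(e,(N,0))$ exists for every smooth $N$. This number and $\bp(e)$ are continuous for the norm $\sum_{j\le2}\sup r^\tau|\nz^je|$.
\item[(iii)] If $e$ is smooth at infinity, then $F_t(e,\cdot)$ is the $L^2$ pairing with $(\mu,J)+O(\lambda^{-1})$. The error is measured in any $C^j(\Sp)$, and
\begin{equation}\label{aspect}
\mu=\lim r^n(d\,\gamma_{ss}+n\tr_h\gamma),\qquad J=\lim2r^nK(\partial_s,\cdot)|_{T\Sp}.
\end{equation}
\end{enumerate}
\end{lemma}
\Proof We have $Pe=-\cQ(e)=O(r^{-2\tau})$. After integration over the spheres, the two terms in \eqref{flux} are $O(r^{n-2\tau})$ and, if $Z=0$, $O(r^{n-2-\tau})$. The second one vanishes on $\fg$. This gives (i) and (ii). For (iii), note that $F_t$ is the average against $\chi_t'\,ds$ of the integrals over the spheres of $\big(V\dv k-k(\nz V,\cdot)+\pi(X,\cdot)\big)(\partial_s)$, and insert the expansion of $e$.\fin

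The charges are the usual ones \cite{CH,CMT}, and $\mu$ is the mass aspect.

\section{The Kerr--AdS family}

Let $\fg_+=\{\zeta=(N,Z)\in\fg:N>|Z|\}$ and $|\zeta|=(N^2-|Z|^2)^{1/2}$. Charges are called \emph{timelike} if they belong to
$$\cC=\{\theta\in\fg^*:\theta>0\text{ on }\overline{\fg_+}\setminus\{0\}\}.$$
This is the interior of the cone in the positive energy theorem \cite{CMT}. By Kerr--AdS we mean the rotating metrics of \cite{GLPP}, in any dimension, and their images under the anti-de Sitter group. Only their asymptotic region is used.

\begin{lemma}\label{kerr}
Near each point of $\cC$ there is a smooth family $e_\theta$ of Kerr--AdS data, smooth at infinity, with $\bp(e_\theta)=\theta$. The mass aspect $\mu_\theta$ is positive, depends only on $\theta$, and is homogeneous of degree one in $\theta$. On the subspace of those $\theta$ which vanish on $\ker\cD_1$, one can use instead the static slices of Schwarzschild--AdS, moved by isometries of $b$.
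\end{lemma}
\Proof Identify $\fg\simeq\mathfrak{so}(n,2)$ with the conformal Killing fields of the Einstein cylinder $\mathbb R\times\Sp$, through their values $N\partial_0+Z$ at time zero. Then $\fg_+$ is the invariant cone of future timelike fields. On it consider
$$\mathcal Z(\zeta)=\int_\Sp N|\zeta|^{-n}=c_n\int_{U\Sp}(N-Z\cdot\omega)^{1-n},$$
where $U\Sp$ is the unit tangent bundle.

The first expression is the flux of the conserved current $|\zeta|^{-n}\zeta$, so $\mathcal Z$ is invariant. The second shows that $\mathcal Z$ has positive definite Hessian. It also shows that $\mathcal Z$ tends to infinity at $\partial\fg_+$, because there $N-Z\cdot\omega$ has a zero of order at least two and $\dim U\Sp<2(n-1)$. Hence $2\mathcal Z+\theta$ has a unique critical point for each $\theta\in\cC$, and $-2\,d\mathcal Z:\fg_+\to\cC$ is a diffeomorphism.

The flow of $\zeta\in\fg_+$ preserves the Hessian of $\mathcal Z$ at $\zeta$. So $\zeta$ is conjugate to some $c(\partial_0+a)$ with $a\in\mathfrak{so}(n)$ of operator norm less than one. The adjoint action of the latter is invertible on the Cartan complement of $\mathfrak{so}(2)\oplus\mathfrak{so}(n)$. Therefore $c$, $a$ and the conjugating element can locally be chosen smooth in $\zeta$.

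Take the Kerr--Schild metric of \cite{GLPP} with rotation matrix $a$ and mass parameter $c^{-n}$, which is smooth in $(c,a)$ near infinity, and apply the conjugation. In the static orthonormal frame, its difference from the anti-de Sitter metric is $r^{-n}$ times a tensor smooth in $1/r$. The leading term is
$$2(r|\zeta|)^{-n}(u^\flat\pm ds)^2,\qquad u=\zeta/|\zeta| .$$
This is read off from \cite{GLPP} for $\zeta=c(\partial_0+a)$, and the expression is covariant. For a suitable time orientation, \eqref{aspect} now gives the fluid densities of \cite{BLLM},
$$\mu=2|\zeta|^{-n}\big(nN^2|\zeta|^{-2}-1\big),\qquad J=-2nN|\zeta|^{-n-2}Z .$$
Their moments are exactly $-2\,d\mathcal Z_\zeta$. The static slices correspond to $Z=0$ and have the same aspect $2d\,N^{-n}$.\fin

\section{The linearized operator on distant annuli}

For a source $f$ supported in $A$, define its \emph{slow part} $\cM f=(\cM_0f,\cM_1f)$ on $\Sp$ by
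$$\int\langle f,\xi_\eta\rangle\,d\mu(b)=\int_\Sp\langle\cM f,\eta\rangle\quad\text{for all }\eta .$$
The map $\cM$ has size $\lambda^n$. We identify $\Pi\cM f$ with the restriction of this functional to $\fg$. It vanishes when $f=Pv$ with $v$ supported in $A$.

Choose $\beta\in C_c^\infty(t,t+L)$ with
\begin{equation}\label{beta}
\int\beta\,ds=1,\qquad\int\beta\kappa\,ds=0,\qquad|\partial_s^j\beta|\le C_j/L .
\end{equation}
For this, add to a bump function of width $L$ a multiple of a fixed function of mean zero supported in $(t,t+1)$. For $m=(m_0,m_1)$ and trace-free symmetric tensors $\sigma_0,\sigma_1$ on $\Sp$, set
$$\cE m=r^{-n}\beta\,m,\qquad\cW(\sigma_0,\sigma_1)=\beta\,(r^{2-n}\sigma_0,\ r^{1-n}\sigma_1).$$
From \eqref{beta} and the formulas in the proof of Lemma \ref{kids},
\begin{equation}\label{EW}
\cM\cE=1,\qquad P\cW(\sigma_0,\sigma_1)=\cE(\dv\dv\sigma_0,\ \dv\sigma_1).
\end{equation}
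The next lemma says that only the slow part of a source is expensive.

\begin{lemma}\label{fast}
There is a linear map $\cR_0$ of size $1$, preserving support in $A$, with $P\cR_0f=f-\cE\cM f$.
\end{lemma}
\Proof Since $\cE\cM$ has size $1$, we may assume that $\cM f=0$. Consider the pure trace perturbation
$$v=\beta\,(r^{2-n}\varphi_0h,\ r^{1-n}\varphi_1h),$$
where $\varphi_0,\varphi_1$ are functions on $\Sp$. Lemma \ref{kids} and \eqref{beta} give $\cM Pv=0$ and
$$\int(Pv)_0\,e^{-s}w=-d\int_\Sp\varphi_0w,\qquad\int\langle(Pv)_1,X_{0,w}\rangle=-d\int_\Sp\varphi_1w .$$
Choose $\varphi_0,\varphi_1$ so that these moments agree with those of $f$ for all $w$. They depend on $f$ through maps of sizes $\lambda^{n-2}$ and $\lambda^{n-1}$, so $f\mapsto v$ has size $1$.

After subtracting $Pv$, the source $f_0$ is orthogonal to all $e^{\pm s}w$, and $f_1$ is orthogonal to all $X_{Z,w}$. We now take $k=a\,ds^2$ and $\pi=c\,ds^2+ds\otimes p+p\otimes ds$, with $p$ tangential. The equation $P(k,\pi)=f$ becomes
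\begin{gather*}
(r^da)''-r^da=r^df_0,\qquad(r^np)'=r^nf_1^{\rm tan},\\
(r^dc)'+r^{d-1}\dv_hp=r^df_1(\partial_s).
\end{gather*}
Integrate from $s=t$ with zero initial values. The solutions of the adjoint homogeneous system are precisely the $e^{\pm s}w$ and the $X_{Z,w}$. The orthogonality relations therefore say that $a,p,c$ vanish for $s\ge t+L$. This step has size $1$ too.\fin

\begin{proposition}\label{inverse}
There is a linear map $\cR=\cB+\cR'$, preserving support in $A$, with
$$P\cR f=f-\cE\Pi\cM f,\qquad\|r^{n-2}\cR'f\|_j\le\big(C_j+O(\lambda^{-1})\big)\|r^nf\|_0 .$$
\end{proposition}
\Proof Let $f'=\cK f$, and let $k=r^2\cG_0f_0'$, computed on each sphere. Then
$$f''=f'-P(k,0)=(\Pi f_0',f_1'),$$
so $\cM_0f''\in\ker\cD_0$. Set
$$\cR'f=(k,0)+\cR_0f''+\cW(0,\cG_1\cM_1f'').$$
The identity follows from \eqref{EW} and Lemmas \ref{local}, \ref{sphere} and \ref{fast}, since $\Pi\cM f''=\Pi\cM f$. The first term of $\cR'f$ gives the constant $C_j$. The other two have sizes $1$ and $\lambda$, and their loss of derivatives is absorbed by $\cK$.\fin

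By duality, this is a Poincar\'e--Korn inequality for $(\Tz,\Sz)$ on $A$, modulo KIDs and with no boundary condition, with constant $O(\lambda^2)$. The functions $V_N$ show that the exponent cannot be lowered. For the source created by cutting off a solution, however, one can do better.

\begin{lemma}\label{cut}
Let $\bar e$ be the difference of two data of order $\tau\in(n/2,n-1)$, and let $m=\cM[P,\chi_t]\bar e$. For every small $\epsilon>0$,
$$|\cG_0m_0|_j\le C_j(1+\lambda^{n-2-\tau+\epsilon}),\qquad|\cG_1m_1|_j\le C_j\lambda^{n-1-\tau+\epsilon}.$$
\end{lemma}
\Proof The pair $m$ represents $F_t(\bar e,\cdot)$. We compute it with \eqref{flux}, for a fixed $t_0$. The term $F_{t_0}$ is a fixed smooth pair. Each derivative $D$ falling on $\bar e$ costs a factor $r$. Hence the term in $P\bar e$ is an integral in $s$ of tensors of $C^{j,\epsilon}(\Sp)$-norm at most $C_jr^{n-2\tau+j+\epsilon}$. For $\epsilon<2\tau-n$ it contributes at most $C_j\lambda^j$.

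In the last term of \eqref{flux} we use Lemma \ref{kids}, and integrate by parts on $\Sp$ to remove the derivatives from $\tilde N$ and $w$. Each of them comes with a compensating factor $r^{-1}$. What is left is an operator of order two in $N$, and of order one in $Z$. Their coefficients have $C^{j,\epsilon}(\Sp)$-norms at most
$$C_j\int_{t_0}^{t+1}r^{n-2-\tau+j+\epsilon}ds\qquad\text{and}\qquad C_j\int_{t_0}^{t+1}r^{n-1-\tau+j+\epsilon}ds$$
respectively. Since $\cG_0$ and $\cG_1$ gain two derivatives and one derivative in H\"older spaces, the result follows.\fin

\section{The gluing theorem in dimension $n\ge4$}

\begin{theorem}\label{main}
Let $n\ge4$, let $e$ be data of order $\tau>n/2$ with timelike charges, and let $\varepsilon>0$. There is $L$, with $L=1$ if $n\ge5$, such that for all large $t$ there is a smooth solution $e^t$ of the vacuum constraints with
$$e^t=e\ \text{ on }\{s\le t\},\qquad e^t=e_{\theta(t)}\ \text{ on }\{s\ge t+L\},\qquad|\theta(t)-\bp(e)|\le\varepsilon .$$
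For all $j$ and all $\tau'<\min(\tau,n-2)$, we have $\sup r^{\tau'}|\nz^j(e^t-e)|\to0$ as $t\to\infty$. If $e$ is time-symmetric, $e^t$ can be taken time-symmetric, with a Schwarzschild--AdS end.
\end{theorem}
\Proof Decreasing $\tau$, we may assume that $\tau<n-2$ if $n\ge5$, and that $\tau<3$ if $n=4$. Let $\theta$ range over the closed ball of radius $\varepsilon$ around $\bp(e)$, with $\varepsilon$ small enough for Lemma \ref{kerr}. All estimates are uniform in $\theta$. Put $\bar e=e_\theta-e$ and $f=[P,\chi_t]\bar e$. We look for $e^t=e+\chi_t\bar e+v$, with $v$ supported in $A$. Then
$$\Phi(e^t)=Pv+f+\cN(v),\qquad\cN(v)=\cQ(e^t)-(1-\chi_t)\cQ(e)-\chi_t\cQ(e_\theta),$$
and $\cN(v)$ is supported in $A$. Set
$$v_1=\cR_0f+\cW(\cG_0\cM_0f,\cG_1\cM_1f),$$
so that $Pv_1=f-\cE\Pi\cM f$. We solve
\begin{equation}\label{fix}
v=-v_1-\cR\cN(v),
\end{equation}
which implies $\Phi(e^t)=\cE\Pi\cM(f+\cN(v))$.

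\emph{The case $n\ge5$.} Fix $\tau_1\in(n/2,\tau)$, as close to $\tau$ as we wish. Lemmas \ref{fast} and \ref{cut} give $\|v_1\|_j=O(\lambda^{-\tau_1})$. On a ball $\|v\|_0\le C\lambda^{-\tau_1}$, the map $\cN$ is $O(\lambda^{-2\tau_1})$ and has Lipschitz constant $O(\lambda^{-\tau_1})$. The norm of $\cR$ is $O(\lambda^2)$ and $\tau_1>2$. So \eqref{fix} is a contraction for large $t$. Moreover $\Pi\cM\cN(v)=O(\lambda^{n-2\tau_1})=o(1)$.

\emph{The case $n=4$.} Here we put $\tau_1=2$. Since $\tau>2$, Lemma \ref{cut} gives $|\cG_0\cM_0f|_j\le C_j$. By \eqref{beta},
$$\|r^2v_1\|_j\le C_j/L+o(1),$$
and $\|r^2e\|_j+\|r^2e_\theta\|_j=o(1)$. On the ball $\|r^2v\|_0\le2C_0/L$ we have, for large $t$,
$$\|r^4\cN(v)\|_0\le CL^{-2},\qquad\|r^4(\cN(v)-\cN(v'))\|_0\le CL^{-1}\|r^2(v-v')\|_0 .$$
By Proposition \ref{inverse}, \eqref{fix} is a contraction if first $L$ and then $t$ are large. Integrating over the length $L$ of the annulus gives $|\Pi\cM\cN(v)|\le C/L$. We fix $L$ so that this is less than $\varepsilon/2$.

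\emph{The choice of $\theta$.} The fixed point is continuous in $\theta$. By Lemma \ref{charges}(i),
$$\Pi\cM(f+\cN(v))=\theta-\bp(e)+\text{a continuous term of norm at most }\varepsilon .$$
Brouwer's theorem provides $\theta(t)$ for which this vanishes. Then $\Phi(e^t)=0$.

\emph{Regularity.} Write \eqref{fix} as $v+\cB\cN(v)=-v_1-\cR'\cN(v)$. The right-hand side is smooth and $O(\lambda^{-\tau_1})$ in every norm $\|\cdot\|_j$. Apply $j$ derivatives, the last one as a difference quotient. Commutators of $\cB$ with derivatives have the same order as $\cB$. So the only term not controlled by lower derivatives is $\cB\circ d\cQ(e^t)$ applied to the $j$-th derivative of $v$. This operator does not depend on $j$, and has norm $O(\lambda^{-\tau_1})$ for $\|\cdot\|_0$. By induction $v$ is smooth and $\|v\|_j=O(\lambda^{-\tau_1})$, which gives the stated convergence.

Finally, none of our linear operators mixes the two components. If $K=0$ and the static family is used, then $\pi$ and the momentum constraint vanish throughout.\fin

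For $n\ge5$ one may take $\tau'>n/2$. Thus data with an exact Kerr--AdS end are dense among data with timelike charges, in a topology for which the charges are continuous.

\section{Gluing with added energy}

\begin{theorem}\label{waves}
Let $n\ge3$ and let $e$ be data smooth at infinity, with mass aspect $\mu$. Let $\theta_0\in\cC$ agree with $\bp(e)$ on $\ker\cD_1$. Assume that
$$\text{\rm(a)}\quad\mu_{\theta_0}>\mu\text{ on }\Sp,\qquad\text{or}\qquad\text{\rm(b)}\quad n\ge5\text{ and }\theta_0-\bp(e)\in\cC .$$
Then for all large $t$ there is a smooth solution of the vacuum constraints, equal to $e$ on $\{s\le t\}$, to $e_{\theta(t)}$ on $\{s\ge t+1\}$, and $O(\lambda^{-n/2})$ in between. Moreover $\theta(t)\to\theta_0$.

If $e$ is time-symmetric, the family $e_\theta$ may be replaced by any single time-symmetric solution, smooth at infinity, whose mass aspect or charges satisfy {\rm(a)} or {\rm(b)}. The glued data are then time-symmetric.
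\end{theorem}

By homogeneity, (a) is achieved by adding to $\bp(e)$ the charges of a heavy enough Schwarzschild--AdS metric. So all data which are smooth at infinity can be given a Kerr--AdS end.
\medskip

\Proof Take $L=1$. Let $\theta$ range over a small closed ball around $\theta_0$, keeping its restriction to $\ker\cD_0$ fixed. Put $q_0=\mu_\theta-\mu$ in case (a), and $q_0=\mu_{\theta_0-\bp(e)}$ in case (b). In both cases $q_0>0$ and $\Pi(\mu_\theta-\mu-q_0)=0$. The perturbation
$$v_1=\cW(\cG_0(\mu_\theta-\mu-q_0),0)$$
is zero in case (a), and is $O(\lambda^{2-n})=O(\lambda^{-(n+1)/2})$ in case (b). With $\bar e=e_\theta-e$, the source $f=[P,\chi_t]\bar e-Pv_1$ satisfies
$$\|f\|_j=O(\lambda^{-n}),\qquad\cM_0f=q_0+O(\lambda^{-1}).$$

\emph{A frequency splitting.} Let $T=\lambda^{-3/2}$ and
$$\cL=1-(1-e^{T\Delta})(1-e^{T(\Delta+d)}),\qquad\sigma(q)=\frac d{d-1}\,\cD_0\int_0^T\!\!\int_0^Te^{x\Delta+y(\Delta+d)}q\,dx\,dy .$$
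The heat kernel bounds and the rotation invariance give
\begin{equation}\label{heat}
|D^j\cL q|\le C_j\lambda^{3j/4}|q|_0,\qquad|\sigma(q)|_j\le C_jT|q|_j,\qquad\dv\dv\sigma(q)=(1-\cL)q .
\end{equation}

\emph{The wave.} Choose trace-free symmetric tensors $\sigma_i$ on $\Sp$, finite in number, with $\sum|\sigma_i|^2=1$. Choose $\vartheta_i\in C_c^\infty(t,t+1)$ with disjoint supports, of size $O(\lambda^{-n/2})$ with all derivatives, such that
$$\int\vartheta_ir^{n-2}ds=\int\vartheta_ir^{n-2}\kappa\,ds=0,\qquad\frac14\int(\vartheta_i')^2r^d\cosh s\,ds=1 .$$
For $|q|_3$ small, set $W=(q_0+\cL q)^{1/2}\sum\vartheta_i\sigma_i$, which we view as a perturbation of $k$. Lemma \ref{kids} gives $\cM PW=0$, and \eqref{heat} gives $PW=O(\lambda^{-(n+1)/2})$.

Let $Y$ be the perturbation with $K=0$ and $g=ds^2+r^2h\exp W$. The spheres have the same mean curvature $H$ for $g$ as for $b$. The formula $R(g)=R_{\rm sphere}-2H'-H^2-|\mathrm{II}|^2$ and \eqref{heat} then give
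\begin{gather*}
\Phi(Y)=PW-\tfrac14|W'|^2+O(\lambda^{-n-1/2}),\\
\cM_0\big(\tfrac14|W'|^2\big)=q_0+\cL q+O(\lambda^{-1/2}).
\end{gather*}
These estimates hold with all derivatives. They also hold for differences, with an additional factor $|\delta q|_3$.

\emph{The fixed point.} We look for a solution of the form
$$e^t=e+\chi_t\bar e-v_1+Y-\cR_0PW+v,\qquad\|v\|_0\le\lambda^{5/4-n}.$$
Since $P\cR_0PW=PW$, we can write $\Phi(e^t)=Pv+f-\frac14|W'|^2+\cN(q,v)$. Here $\cN$ is supported in $A$. It consists of the error above and of quadratic terms with at least one factor $O(\lambda^{-(n+1)/2})$ or $v$. As $n\ge3$,
$$\|\cN\|_0=O(\lambda^{-n-1/4}),\qquad\|\delta\cN\|_0\le C\big(\lambda^{-n-1/4}|\delta q|_3+\lambda^{-n/2}\|\delta v\|_0\big).$$
Put $\tilde f=f-\frac14|W'|^2+\cK\cN$, which is $O(\lambda^{-n})$ in every norm. Define $\rho(q,v)$ by $\cM_0\tilde f=\rho-\cL q$. We solve the system
$$q=\rho(q,v),\qquad v=-\cB\cN-\cR_0\tilde f-\cW\big(\sigma(q),\cG_1\cM_1\tilde f\big).$$
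The two right-hand sides are $O(\lambda^{-1/4})$ and $O(\lambda^{1-n})$. Their variations are bounded respectively by
$$C\big(\lambda^{-1/4}|\delta q|_3+\lambda^{n/2}\|\delta v\|_0\big)\quad\text{and}\quad C\big(\lambda^{1-n}|\delta q|_3+\lambda^{1-n/2}\|\delta v\|_0\big).$$
For the norm $|q|_3+\lambda^{n-5/4}\|v\|_0$, we thus have a contraction of a small fixed ball, with constant $O(\lambda^{-1/4})$.

At the fixed point $\cM_0\tilde f=(1-\cL)q$. By \eqref{EW} and \eqref{heat},
$$\Phi(e^t)=\cE(0,\Pi\cM_1\tilde f),\qquad\Pi\cM_1\tilde f=(\theta-\bp(e))|_{\ker\cD_1}+O(\lambda^{-1/4}).$$
Brouwer's theorem gives $\theta(t)$. The function $q=\rho$ is smooth, and $v$ is smooth by the argument used for Theorem \ref{main}. In the time-symmetric case the momentum components vanish identically, so no parameter is needed.\fin

\section{The obstruction in dimension three}

We first show that the rate $n-2$ in Theorem \ref{main} cannot be exceeded. For $n=3$, the next theorem applies to every $\tau>n/2$.

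\begin{theorem}\label{closed}
Let $\tau>\max(n/2,n-2)$, and let $e$ be data of order $\tau$ with timelike charges. Suppose that $e$ is a limit, in the norm of Lemma \ref{charges}(ii), of data each equal to some $e_\theta$ near infinity. Then the mass aspect of $e$ is $\mu_{\bp(e)}$.

For every $n\ge3$ there are complete time-symmetric data on $\mathbb R^n$, smooth at infinity and with timelike charges, whose mass aspect is different from $\mu_{\bp(e)}$.
\end{theorem}
\Proof The first assertion follows from Lemma \ref{charges}(ii) and the continuity of $\theta\mapsto\mu_\theta$.

For the second, let $\varphi$ be a small nonzero spherical harmonic of degree two. Solve the equation $R(u^{4/(n-2)}b)=-n(n-1)$ on $\{s\ge1\}$, with $u=1+\delta(1+\varphi)$ at $s=1$ and $u\to1$ at infinity. The linearized equation $\Delta_bv=nv$ separates, and each decaying mode is asymptotic to a positive multiple of $r^{-n}$. By barriers, $u=1+\delta v+O(\delta^2r^{-n})$, and the metric is smooth at infinity \cite{ACF}. So
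$$\mu=\delta(c_0+c_2\varphi)+O(\delta^2)>0,\qquad c_0,c_2>0,$$
while $\mu_{\bp(e)}=\delta c_0+O(\delta^2)$. These differ for small $\delta>0$. Since $\mu>0$, the charges are timelike, and Theorem \ref{waves} glues hyperbolic space inside this end.\fin

For $n=3$ the obstruction persists under almost no assumption on the size of the deformation.

\begin{theorem}\label{lsc}
Let $n=3$. Let $g$ and $g_i$ be metrics on an end, smooth at infinity, with scalar curvature at least $-6$. Let $\mu$ and $\mu_i$ be their mass aspects \eqref{aspect}. Assume that $g_i=g$ on $\{s\le t_i\}$ with $t_i\to\infty$, and that $|g_i-b|\le Cr^{-\epsilon}$ for some $C$ and $\epsilon>0$ independent of $i$. Then for every smooth $N>0$,
$$\liminf_{i\to\infty}\int_\Sp N\mu_i\ge\int_\Sp N\mu .$$
\end{theorem}
\Proof We may assume that $\epsilon<1$ and that $\int N\mu_i$ is bounded above. Put $V=Nr$. Let $S_-$ be the level set $\{V=ce^{t_i}\}$, with $c$ fixed so small that it lies in $\{s<t_i\}$. Let $S_+$ be a level set much further out, depending on $i$. Let $\Omega$ be the region between them, with the metric $g_i$, and let $\nu$ be the unit normal pointing towards infinity.

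Since $\Tz V=O(r^{-1})$, the principal curvatures of these surfaces for $b$ are $1+O(r^{-2})$. The Gauss equation for $b$ gives $H-2-K_S=O(r^{-4})$, where $K_S$ is the Gauss curvature. The perturbation $\gamma$ changes $H$ by $-\gamma_{ss}+\frac12\partial_s\tr_h\gamma+O(r^{-4})$, and $K_S$ by $O(r^{-4})$. Hence
\begin{equation}\label{hawking}
H-2-K_S=-\tfrac12\mu\,r^{-3}+O(r^{-4})\quad\text{on }S_-,
\end{equation}
and likewise with $\mu_i$ on $S_+$. We take $S_+$ so far out that all errors on it tend to zero with $i$.

\emph{The twisted spinors.} Let $\sigma_j$ denote Hermitian Clifford multiplication, with $\sigma_j^2=1$, and let $\sigma^{jl}=\frac12[\sigma^j,\sigma^l]$. Along $S_\pm$ write $\psi=\psi^++\psi^-$, where $\sigma_\nu\psi^\pm=\pm\psi^\pm$. Twist the spinor bundle by a Hermitian line bundle whose connection makes the bundle of the $\psi^+$ flat along $S_\pm$, for the intrinsic connection.

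The curvature so prescribed on $S_\pm$ is half the Gauss curvature form, up to sign. That form differs by $O(r^{-2})$, as a form on $\Sp$, from the one of $N^{-2}h$. We can therefore use the pull-back of a fixed connection on $\Sp$, modified in unit collars of $S_\pm$. Define $B$ by $\frac12\sigma^{jl}[\nabla_j,\nabla_l]=-\frac14R-\sigma(B)$. Then
$$\dv B=0,\qquad|B|\le Cr^{-2},\qquad B\cdot\nu=-\tfrac12K_S\ \text{ on }S_\pm .$$
Set
$$M_j=-\tfrac12(1+\sigma(B))\sigma_j,\qquad\hat\nabla_j=\nabla_j+M_j,\qquad\hat D=\sigma^j\hat\nabla_j .$$
The matrices $\sigma^{jl}M_l=B^j-\sigma^j$ are Hermitian, and $M_j^*\sigma^{jl}M_l=\frac32-\sigma(B)-\frac12|B|^2$. Consequently the field $U^j=\operatorname{Re}\langle\psi,\sigma^{jl}\hat\nabla_l\psi\rangle$ satisfies
\begin{align}
\dv U&=|\hat D\psi|^2-|\hat\nabla\psi|^2-\tfrac14(R+6-2|B|^2)|\psi|^2,\label{witten}\\
U\cdot\nu&=\operatorname{Re}\langle\psi,D_S\psi\rangle+\tfrac12(H-K_S)|\psi|^2-|\psi^+|^2+|\psi^-|^2 .\label{bdry}
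\end{align}
Here $D_S$ is the boundary Dirac operator, which is self-adjoint and exchanges $\psi^+$ and $\psi^-$.

\emph{The boundary value problem.} Let $\phi$ be a parallel section of the flat bundle on $S_+$, with $|\phi|^2=V$. We solve
$$\hat D\psi=0,\qquad\psi^+=\phi\ \text{ on }S_+,\qquad\psi^-=0\ \text{ on }S_- .$$
These boundary conditions are elliptic \cite{BB}. The current $I^j=\langle\psi,\sigma^j\psi\rangle$ of a solution satisfies
$$|I|=|\psi|^2,\qquad I\cdot\nu=|\psi^+|^2-|\psi^-|^2,\qquad\dv I=3|\psi|^2-B\cdot I .$$
Integrating the last equation shows that the homogeneous problem has no nonzero solution. The same holds for the adjoint problem, in which the signs and the chiralities are reversed. So $\psi$ exists.

We have $|\nabla\log V|\le1+CV^{-\epsilon}$. For $\omega=V^{-3}\exp(-C'V^{-\epsilon})$ with $C'$ large, it follows that $\dv(\omega I)\ge\omega V^{-\epsilon}|\psi|^2$. Hence
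\begin{equation}\label{upper}
\int_{S_-}\omega|\psi|^2+\int_\Omega\omega V^{-\epsilon}|\psi|^2\le\int_\Sp N^{-2}+o(1).
\end{equation}
In particular $\int_\Omega|B|^2|\psi|^2\to0$.

Now integrate \eqref{witten}, using \eqref{hawking}, \eqref{bdry} and $D_S\phi=0$. The term in $\psi^-$ on $S_+$ has the favourable sign, and we obtain
\begin{equation}\label{final}
\int_\Sp N\mu_i+o(1)\ge4\int_\Omega|\hat\nabla\psi|^2+\int_{S_-}\mu\,r^{-3}|\psi|^2 .
\end{equation}
By \eqref{upper}, $\int_\Omega|\hat\nabla\psi|^2$ is therefore bounded.

\emph{The boundary value of $|\psi|$.} Along radial lines,
$$\partial_s|\psi|\le\big(\tfrac12+Cr^{-\epsilon}\big)|\psi|+C|\hat\nabla\psi| .$$
Integrating inwards from $S_+$, where $|\psi|^2\ge V$, we get on $S_-$
$$V^{-1/2}|\psi|\ge1-o(1)-C\int r^{-1/2}|\hat\nabla\psi|\,ds .$$
By the Cauchy--Schwarz inequality, the last integral is $O(e^{-3t_i/2})$ in $L^2(\Sp)$. On the other hand, \eqref{upper} gives $\int_\Sp N^{-2}V^{-1}|\psi|^2\le\int_\Sp N^{-2}+o(1)$. These two bounds force $V^{-1}|\psi|^2\to1$ in $L^1(\Sp)$. The last term of \eqref{final} thus tends to $\int_\Sp N\mu$.\fin

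For $n=3$, the static Schwarzschild--AdS metric of mass $m$ has mass aspect $4m$. Theorems \ref{waves} and \ref{lsc} together give the exact price of the gluing.

\begin{corollary}
Let $n=3$, and let $g$ be a time-symmetric solution, smooth at infinity, with mass aspect $\mu$. Let $g'$ be a static Schwarzschild--AdS metric, possibly moved by an isometry of $b$, with mass aspect $\mu'$. Consider time-symmetric vacuum gluings of $g$ to $g'$, performed arbitrarily far out, with a uniform bound $|g_i-b|\le Cr^{-\epsilon}$. Such gluings exist if $\mu'>\mu$ everywhere, and only if $\mu'\ge\mu$ everywhere.

In particular, the infimum of the masses of the centred ends which can be attached is $\frac14\max\mu$, whereas the energy of $g$ is the mean value of $\frac14\mu$.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{ACF} L.~Andersson, P.~T. Chru\'sciel and H.~Friedrich. On the regularity of solutions to the Yamabe equation and the existence of smooth hyperboloidal initial data for Einstein's field equations. \emph{Comm. Math. Phys.}, 149:587--612, 1992.

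\bibitem{BB} C.~B\"ar and W.~Ballmann. Boundary value problems for elliptic differential operators of first order. \emph{Surv. Differ. Geom.}, 17:1--78, 2012.

\bibitem{BLLM} S.~Bhattacharyya, S.~Lahiri, R.~Loganayagam and S.~Minwalla. Large rotating AdS black holes from fluid mechanics. \emph{JHEP}, 09:054, 2008.

\bibitem{CCN} P.~T. Chru\'sciel, A.~Cogo and A.~N\"utzi. A Bogovski\u\i-type operator for Corvino--Schoen hyperbolic gluing. arXiv preprint, 2024.

\bibitem{CD03} P.~T. Chru\'sciel and E.~Delay. On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications. \emph{M\'em. Soc. Math. Fr.}, 94, 2003.

\bibitem{CD09} P.~T. Chru\'sciel and E.~Delay. Gluing constructions for asymptotically hyperbolic manifolds with constant scalar curvature. \emph{Comm. Anal. Geom.}, 17:343--381, 2009.

\bibitem{CGNP} P.~T. Chru\'sciel, G.~J. Galloway, L.~Nguyen and T.-T. Paetz. On the mass aspect function and positive energy theorems for asymptotically hyperbolic manifolds. arXiv:1801.03442, 2018.

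\bibitem{CH} P.~T. Chru\'sciel and M.~Herzlich. The mass of asymptotically hyperbolic Riemannian manifolds. \emph{Pacific J. Math.}, 212:231--264, 2003.

\bibitem{CMT} P.~T. Chru\'sciel, D.~Maerten and P.~Tod. Rigid upper bounds for the angular momentum and centre of mass of non-singular asymptotically anti-de Sitter space-times. \emph{JHEP}, 11:084, 2006.

\bibitem{Cor} J.~Cortier. Gluing construction of initial data with Kerr--de Sitter ends. arXiv:1202.3688, 2012.

\bibitem{Co} J.~Corvino. Scalar curvature deformation and a gluing construction for the Einstein constraint equations. \emph{Comm. Math. Phys.}, 214:137--189, 2000.

\bibitem{CS} J.~Corvino and R.~Schoen. On the asymptotics for the vacuum Einstein constraint equations. \emph{J. Differential Geom.}, 73:185--217, 2006.

\bibitem{CM} M.~Costabel and A.~McIntosh. On Bogovski\u\i\ and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains. \emph{Math. Z.}, 265:297--320, 2010.

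\bibitem{CR} S.~Czimek and I.~Rodnianski. Obstruction-free gluing for the Einstein equations. arXiv:2210.09663, 2022.

\bibitem{DF} E.~Delay and J.~Fougeirol. Hilbert manifold structure for asymptotically hyperbolic relativistic initial data. arXiv preprint, 2016.

\bibitem{GLPP} G.~W. Gibbons, H.~L\"u, D.~N. Page and C.~N. Pope. The general Kerr--de Sitter metrics in all dimensions. \emph{J. Geom. Phys.}, 53:49--73, 2005.

\bibitem{GS} R.~Gicquaud and A.~Sakovich. A definition of the mass aspect function for weakly regular asymptotically hyperbolic manifolds. arXiv preprint, 2025.

\bibitem{KP} V.~A. Kosteleck\'y and M.~J. Perry. Solitonic black holes in gauged $N=2$ supergravity. \emph{Phys. Lett. B}, 371:191--198, 1996.

\bibitem{MOT} Y.~Mao, S.-J. Oh and Z.~Tao. Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties. arXiv:2308.13031, 2023.

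\bibitem{Ra} S.~Raulot. Positive energy-momentum theorems for asymptotically AdS spin initial data sets with charge. arXiv:2601.11728, 2026.

\end{thebibliography}

\end{document}
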